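\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Fact}[Thm]{Fact}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\X}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Log K-semistability of products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a product of normal polarized pairs is log K-semistable if and only if both factors are. The polarizations and cone angles are arbitrary, and the pairs may be singular. The proof characterizes log K-semistability by almost balanced bases of two linear systems whose classes differ in the direction of the log canonical divisor.
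\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

K-stability is the algebraic counterpart of the existence of K\"ahler metrics of constant scalar curvature, and its logarithmic version \cite{Don11}, \cite{OS11} plays the same role for metrics with cone singularities. A product of such metrics is again such a metric, so one expects stability to be preserved by products. This is not visible from the definition. A flag ideal on $X_1\times X_2\times\mathbb{A}^1$ need not come from the factors, as the ideal of a correspondence already shows.

For log Fano pairs with their anticanonical polarizations, the expectation is a theorem of Zhuang \cite{Zhu20}. His proof uses the valuative criterion, which is special to that case. For manifolds without boundary, one can now pass through canonical metrics, by the work of Chen--Cheng \cite{CC21} and the recent forms of the Yau--Tian--Donaldson correspondence \cite{BJ25}, \cite{DZ25}, \cite{Tru26}. To our knowledge, the question has remained open for general polarized pairs.

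In this paper we settle it for semistability. We show in Theorem \ref{main} that \emph{a product of two normal polarized pairs is log K-semistable if and only if both factors are}. Moreover, when a factor is unstable, the stability threshold of a product of log canonical pairs is exactly the smaller of the two thresholds. No assumption is made on the sign of $K_X+D$, and log canonical singularities which are not klt are allowed.

The idea is to find a certificate of semistability which can be multiplied. A minimizer of the K-energy cannot serve, since the K-energy of a K-semistable surface may be unbounded below \cite{TZ26}. Our certificate consists of a basis of sections of a multiple of $L$ and a basis of sections of a multiple of $L-\e(K_X+D)$. Together they define a probability measure on $X$. We ask that both bases be balanced for this measure, up to an error $O(\e^2)$. Theorem \ref{criterion} says that such bases exist exactly when the pair is log K-semistable. The tensor product of two certificates is again a certificate.

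Several ingredients have a history. That the K-energy is a derivative in the direction of the canonical class is the point of view of Boucksom--Jonsson \cite{BJ23}. Approximating it by difference quotients goes back to the Ricci iteration \cite{Rub08}, \cite{Zha23}, and our adjoint test configurations are closely related to the log discrepancy models of Darvas--Zhang \cite{DZ25}. Balanced bases are used as in Donaldson's work \cite{Don01}. The convexity in section \ref{sec.functional} is proved by the iteration of Berndtsson--P\u{a}un \cite{BP10}, combined with the optimal extension theorem.

We stress what is not proved. If both factors are uniformly K-stable, our argument only shows that the product is K-semistable; see Remark \ref{uniform}.

The base field is $\mathbb{C}$. We write $\mathbb{Q}$-line bundles additively and omit pullbacks from the notation.

\section{Preliminary}

\subsection{Basics of log K-semistability}

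A \emph{polarized pair} $((X,D),L)$ consists of a normal projective variety $X$ of dimension $n\geq1$, an effective $\mathbb{Q}$-divisor $D$ with $K_X+D$ $\mathbb{Q}$-Cartier, and an ample $\mathbb{Q}$-line bundle $L$. A cone angle $2\pi\beta$ along a divisor is recorded as the coefficient $1-\beta$ in $D$. Put $V=(L^n)$.

Test configurations $(\X,\cL)$ are normal, and $\cL$ is a relatively semiample $\mathbb{Q}$-line bundle extending $L$. We compactify them over $\mathbb{P}^1$ with a trivial fibre at infinity, and write $\tau$ for the coordinate of $\mathbb{A}^1$. Intersection numbers involving several birational models are computed on a common one. Let $\mathcal{D}$ be the closure of $D\times\mathbb{G}_m$, and put
$$K^{\log}_{\X}=K_{\X/\mathbb{P}^1}+\mathcal{D}+\X_{0,\mathrm{red}}-\X_0 .$$
The energy, the norm and the Mabuchi invariant are
\begin{gather*}
E(\cL)=\frac{(\cL^{n+1})}{(n+1)V},\qquad \|\cL\|=\frac{(L.\cL^n)}{V}-nE(\cL),\\
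M(\cL)=\frac{(K^{\log}_{\X}.\cL^n)}{V}-\frac{n((K_X+D).L^{n-1})}{V}E(\cL).
\end{gather*}

The \emph{weight} of $\sigma\in H^0(kL)$ is the largest $j$ such that $\tau^{-j}\sigma$ is a regular section of $k\cL$ over $\mathbb{A}^1$. A basis of a filtered vector space is \emph{compatible} if every step of the filtration is spanned by some of its members. The \emph{mean weight} is the average weight of a compatible basis.

\begin{Fact}[{\cite[sections 5--9]{BHJ17}}]\label{basic}
{\rm (i)} The invariants above are unchanged by pulling back $\cL$. Adding $c\X_0$ to $\cL$ adds $c$ to $E$, and changes neither $M$ nor the norm. We have $\|\cL\|\geq0$, and $M(\cL)=0$ when $\|\cL\|=0$.

{\rm (ii)} The mean weight of $H^0(kL)$, divided by $k$, tends to $E(\cL)$.

{\rm (iii)} For two test configurations of $(X,L)$,
$$E(\cL')-E(\cL)\leq V^{-1}((\cL'-\cL).\cL^n).$$

{\rm (iv)} The pair is log K-semistable, that is, all log Donaldson--Futaki invariants are non-negative, if and only if $M\geq0$ on all test configurations. In that case $(X,D)$ is log canonical {\rm (}see also \cite[Theorem 6.1]{OS11}{\rm )}.
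\end{Fact}

\begin{Def}
The \emph{stability threshold} $\gamma((X,D),L)$ is the infimum of $M(\cL)/\|\cL\|$ over all test configurations of positive norm.
\end{Def}

For a rational number $t\geq0$, put
$$T=K_X+D+tL,\qquad b=n(T.L^{n-1})/V,$$
and
\begin{equation}\label{Mt}
M_t(\cL):=M(\cL)+t\|\cL\|=V^{-1}((K^{\log}_{\X}+tL).\cL^n)-bE(\cL).
\end{equation}
Then $\gamma\geq-t$ if and only if $M_t\geq0$ on all test configurations. A reader interested only in semistability may take $t=0$ throughout.

\subsection{Filtrations, minimal models and extension of sections}

We use three further known results.

\begin{Fact}[{\cite[Corollary 2.10]{BlJ20}}]\label{BlJ}
Let $H$ be an ample line bundle on $X$ and let $\eta>0$. There is $m_0$ with the following property. For every linearly bounded multiplicative filtration of $\bigoplus_mH^0(mH)$ with non-negative weights, and every $m\geq m_0$, we have $S_m\leq(1+\eta)S$. Here $mS_m$ is the mean weight in degree $m$, and $S=\lim S_m$.
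\end{Fact}

\begin{Fact}[{\cite[Theorem 1.1]{HX13}}]\label{HX}
Let $(Y,B)$ be a dlt pair with rational boundary, projective over a normal variety. Suppose that it has a good minimal model over a dense open subset of the base, and that every stratum of $\lfloor B\rfloor$ meets the preimage of this subset. Then it has a good minimal model over the whole base.
\end{Fact}

\begin{Fact}[{\cite{Blo13}, \cite{GZ15}; see \cite[Theorem 14.4]{HPS18}}]\label{OT}
Let $Y$ be a projective manifold, $H$ a line bundle on $Y$, and $U\subset\mathbb{C}$ a disc with centre $u_0$. Let $\Psi$ be a plurisubharmonic weight on $H$ over $Y\times U$, with $\Psi_{u_0}\not\equiv-\infty$. If $\sigma\in H^0(K_Y+H)$ and $\int_Y|\sigma|^2e^{-\Psi_{u_0}}<\infty$, then there is a holomorphic map $\tilde\sigma\colon U\to H^0(K_Y+H)$ with $\tilde\sigma(u_0)=\sigma$ and
$$\frac1{|U|}\int_U\int_Y|\tilde\sigma(u)|^2e^{-\Psi_u}\leq\int_Y|\sigma|^2e^{-\Psi_{u_0}}.$$
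\end{Fact}

\section{A framework of adjoint test configurations}\label{sec.adjoint}

In sections \ref{sec.adjoint}--\ref{sec.criterion} we fix a log canonical polarized pair and a rational $t\geq0$. The number $\e>0$ is rational and so small that
$$L_\e:=L-\e T$$
is ample. The integer $m$ is such that $mL_\e$ is very ample. The integer $k$ is a multiple of $m$ such that $p:=\e k$ is a sufficiently divisible integer. Constants $C,C_1,C_2,\dots$ depend only on the polarized pair and on $t$.

Fix a log resolution $\tilde X\to X$, and write the pullback of $K_X+D$ as $K_{\tilde X}+\Delta$. Let $\Delta=\Delta_+-\Delta_-$ be the decomposition into positive and negative parts. The coefficients of $\Delta_+$ are at most $1$, and $\Delta_-$ is exceptional over $X$.

\begin{Def}
A \emph{good model} is a smooth variety $\X$ with a $\mathbb{G}_m$-equivariant projective birational morphism to $\tilde X\times\mathbb{P}^1$ which is an isomorphism away from $\tau=0$. We require that $\X_0=\sum b_\alpha E_\alpha$, together with the closure of $\Delta\times\mathbb{G}_m$, have simple normal crossing support.
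\end{Def}

We denote this closure again by $\Delta$. On a good model,
\begin{equation}\label{K}
\cK:=K_{\X/\mathbb{P}^1}+\Delta+\X_{0,\mathrm{red}}-\X_0=K_X+D+\sum A_\alpha E_\alpha .
\end{equation}
Here $A_\alpha$ is the log discrepancy of $E_\alpha$ for the log canonical pair
$$(X\times\mathbb{A}^1,\ D\times\mathbb{A}^1+X\times\{0\}).$$
Thus $A_\alpha\geq0$. The strict transform of $X\times\{0\}$ has $A_\alpha=0$ and $b_\alpha=1$.

Let $s=(s_1,\dots,s_N)$ be a basis of $H^0(mL_\e)$, and let $a=(a_1,\dots,a_N)\in\mathbb{Z}^N$ have average $\bar a$. Up to a power of $\tau$, the base ideal of the sections $\tau^{-a_i}s_i$ is a flag ideal in the sense of \cite{OS11}. Choose a good model on which it is invertible. Over $\mathbb{A}^1$ these sections then generate a line bundle $m\cQ$, where
$$\cQ=L_\e+\sum q_\alpha E_\alpha,\qquad \min a_i\leq mq_\alpha/b_\alpha\leq\max a_i .$$
It is pulled back from a test configuration of $(X,L_\e)$, whose energy we denote by $E(\cQ)$.

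\begin{Def}
The \emph{adjoint} of $\cQ$ is
$$\cA:=\cQ+\e(\cK+tL)=L+\sum(q_\alpha+\e A_\alpha)E_\alpha .$$
The \emph{adjoint weight} of $0\neq\sigma\in H^0(kL)$ is
$$\lambda(\sigma)=\min_\alpha\frac{\operatorname{ord}_{E_\alpha}(\sigma)+k(q_\alpha+\e A_\alpha)}{b_\alpha}.$$
Let $W_k\subset H^0(kL)$ be the space of sections vanishing on the non-klt locus of $(X,D)$, and put $N'=\dim W_k$. We write $\bar\lambda_k(s,a)$ for the mean adjoint weight of $W_k$.
\end{Def}

By the properties of the $A_\alpha$,
\begin{equation}\label{bounds}
\min a_i/m\leq\lambda(\sigma)/k\leq\max a_i/m .
\end{equation}
The divisor $\cA$ is usually not nef. Nevertheless, it defines a test configuration.

\begin{Prop}\label{model}
The section ring of $\cA$ over $\mathbb{A}^1$ is finitely generated. It defines an ample test configuration $(\X^c,\cP)$ of $(X,L)$ with the following properties.

{\rm (i)} The map $\X\dashrightarrow\X^c$ is a birational contraction. It pushes $\cA$ forward to $\cP$, and $\cK$ to $K^{\log}_{\X^c}$.

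{\rm (ii)} On a common resolution, $\cA-\cP$ is effective and supported over $\tau=0$.

{\rm (iii)} $\bar\lambda_k(s,a)/k\to E(\cP)$ as $k\to\infty$.
\end{Prop}

\begin{proof}
We work over $\mathbb{A}^1$. Let $G\sim_{\mathbb{Q}}\e^{-1}\cQ+tL$ be a general effective $\mathbb{Q}$-divisor with small coefficients. For small rational $\delta>0$, put
$$B=\Delta_++\X_{0,\mathrm{red}}-\delta\X_0+G.$$
The pair $(\X,B)$ is log smooth and dlt, no stratum of $\lfloor B\rfloor$ lies in $\X_0$, and
$$K_{\X}+B\sim_{\mathbb{Q}}\e^{-1}\cA+\Delta_- .$$
Over $\mathbb{G}_m$, the right hand side is $\e^{-1}L+\Delta_-$. Since $\Delta_-$ is effective and exceptional, a minimal model program over $X\times\mathbb{G}_m$ contracts it \cite[Theorem 1.8]{Bir12}. On the output, the log canonical divisor is the pullback of $\e^{-1}L$, so this is a good minimal model over $\mathbb{G}_m$. By Fact \ref{HX}, the pair $(\X,B)$ has a log canonical model $\X^c$ over $\mathbb{A}^1$.

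Adding $\e\Delta_-$ to $\cA$ changes neither the sections over $\mathbb{G}_m$ nor the conditions along the $E_\alpha$. Hence $\X^c$ is the Proj of the section ring of $\cA$, whose part of degree $k$ is
$$\bigoplus_{j\in\mathbb{Z}}\tau^{-j}\{\sigma\in H^0(kL)\mid\lambda(\sigma)\geq j\}.$$
So $\X^c$ is a test configuration of $(X,L)$, with weights $\lfloor\lambda\rfloor$. Assertions (i) and (ii) are the usual properties of a log canonical model. Assertion (iii) follows from Fact \ref{basic} (ii) and (\ref{bounds}), because $W_k$ has codimension $O(k^{n-1})$.
\end{proof}

Semistability says that passing to the adjoint cannot lower the energy to first order.

\begin{Prop}\label{KT}
Suppose that $M_t\geq0$ on all test configurations of $(X,L)$. There is $C_1$ such that, for all small $\e$, all $m$, and all $(s,a)$ with $0\leq a_i\leq m$,
$$E(\cP)\geq E(\cQ)-C_1\e^2 .$$
\end{Prop}

\begin{proof}
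The weights of $\cQ$ and $\cP$ in degree $k$ lie in $[0,k]$. So both are semiample on the compactified models, and their energies lie in $[0,1]$. Put $\cP'=\cP+\X_0$ and $\cQ'=\cQ+\X_0$. These are nef, and $(\cP'^{\,n+1})>0$. By Proposition \ref{model} (i) and (\ref{Mt}),
\begin{align*}
(\cQ'.\cP'^{\,n})&=(\cP'^{\,n+1})-\e((K^{\log}_{\X^c}+tL).\cP'^{\,n})\\
&=\Bigl(1-\frac{\e b}{n+1}\Bigr)(\cP'^{\,n+1})-\e VM_t(\cP)
\leq\Bigl(1-\frac{\e b}{n+1}\Bigr)(\cP'^{\,n+1}).
\end{align*}
The Khovanskii--Teissier inequality
$(\cQ'^{\,n+1})(\cP'^{\,n+1})^n\leq(\cQ'.\cP'^{\,n})^{n+1}$
therefore gives
$$(L_\e^n)\,(1+E(\cQ))\leq\Bigl(1-\frac{\e b}{n+1}\Bigr)^{n+1}V\,(1+E(\cP)).$$
Both $(L_\e^n)/V$ and $(1-\e b/(n+1))^{n+1}$ are polynomials in $\e$ of the form $1-\e b+O(\e^2)$, independent of $m,s,a$. Since $E(\cP)\leq1$, the assertion follows.
\end{proof}

We need this inequality in one finite degree, for all flags at once.

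\begin{Cor}\label{finite}
Under the same assumption, for every small $\e$, every sufficiently large and divisible $m$, and then every sufficiently large and divisible $k$,
$$\frac{\bar\lambda_k(s,a)}{k}\geq\frac{\bar a}{m}-C_2\e^2$$
for all bases $s$ and all $a\in\{0,\dots,m\}^N$, with suitable good models.
\end{Cor}

\begin{proof}
For the filtration defined by $\cQ$, the section $s_i$ has weight at least $a_i$. Hence $S_m\geq\bar a/m$, while $S=E(\cQ)\leq1$. By Fact \ref{BlJ}, for large $m$ we have $E(\cQ)\geq\bar a/m-\e^2$ for all $(s,a)$. Fix such an $m$. By Propositions \ref{model} and \ref{KT}, each single $(s,a)$ satisfies the required inequality for large $k$, with $C_2=C_1+2$.

It remains to choose $k$ uniformly. There are finitely many $a$, so fix one. The bases $s$ form an algebraic variety. Apply functorial resolution to the family of base ideals, and then generic smoothness and Noetherian induction. This divides the variety of bases into finitely many irreducible strata such that, over a finite \'etale cover of each stratum, the good models form a smooth family. We may assume that the $E_\alpha$ form smooth families of irreducible divisors and that $b_\alpha,q_\alpha,A_\alpha$ are constant.

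In such a family, $\dim\{\sigma\in W_k\mid\lambda(\sigma)\geq y\}$ is upper semicontinuous for each $k$ and each rational $y$. Consequently a very general member of the family minimizes $\bar\lambda_k$ for all $k$ simultaneously. It suffices to choose $k$ large for these finitely many members.
\end{proof}

\section{A convex functional on bases}\label{sec.functional}

No stability is assumed in this section. Fix $\e,m,k$ with $W_k\neq0$, and a Fubini--Study weight $\phi_0$ on $L$. We regard tuples of sections as column vectors and write $|s|^2=\sum|s_i|^2$.

Let $s$ be a basis of $H^0(mL_\e)$, and let $\sigma$ be a tuple of sections of
$$kL=p\,(K_X+D+\e^{-1}L_\e+tL).$$
In local coordinates $z$ on $\tilde X$ in which $\Delta=\sum\delta_i\{z_i=0\}$, the expression
$$\nu_{s,\sigma}=|\sigma|^{2/p}\,|s|^{-2/(\e m)}\,e^{-t\phi_0}\prod|z_i|^{-2\delta_i}\,|dz|^2$$
defines a global measure. Let $Z(s,\sigma)$ be its mass. It is finite exactly when all entries of $\sigma$ vanish along the components with $\delta_i=1$, that is, when they belong to $W_k$.

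For a basis $\sigma$ of $W_k$, put
\begin{gather*}
F(s,\sigma)=-\e\log Z(s,\sigma)+\frac{\log|\det\sigma|^2}{kN'}-\frac{\log|\det s|^2}{mN},\\
f(s)=\max_\sigma F(s,\sigma),
\end{gather*}
where determinants are taken with respect to fixed bases. The function $F$ is unchanged when either basis is multiplied by a scalar or by a unitary matrix. On the unit sphere of $W_k^{N'}$, the mass $Z$ is positive and continuous, and $F\to-\infty$ as $\det\sigma\to0$. So the maximum exists. Up to scalars, the maximizers stay in a compact set of bases when $s$ does.

For a Hermitian matrix $A$ with operator norm $\|A\|$, the definition gives
\begin{equation}\label{Lip}
|f(e^{A/2}s)-f(s)|\leq2\|A\|/m .
\end{equation}
Finally, put $\rho=\nu_{s,\sigma}/Z(s,\sigma)$ and
$$\mu(s,\sigma)=\int\frac{ss^*}{|s|^2}\,d\rho,\qquad \mu'(s,\sigma)=\int\frac{\sigma\sigma^*}{|\sigma|^2}\,d\rho .$$
These are positive Hermitian matrices of trace one.

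\begin{Prop}\label{derivative}
The basis $\sigma$ maximizes $F(s,\cdot)$ if and only if $\mu'(s,\sigma)=I/N'$. In that case, for every Hermitian $A$,
$$\frac{d}{du}\Big|_{u=0}f(e^{uA/2}s)=\frac1m\tr\bigl(A(\mu(s,\sigma)-I/N)\bigr).$$
\end{Prop}

\begin{proof}
For Hermitian $B$, the derivative of $F(s,e^{uB/2}\sigma)$ at $u=0$ is
$$-k^{-1}\tr(B(\mu'-I/N')).$$
So the condition is necessary. Conversely, assume it. Let $g$ be invertible, and write $g^*g=e^B$. For unit vectors $x$ we have $\log\langle e^Bx,x\rangle\geq\langle Bx,x\rangle$. Together with Jensen's inequality, this gives
$$\e\log\frac{Z(s,g\sigma)}{Z(s,\sigma)}\geq\frac1k\int\log\frac{|g\sigma|^2}{|\sigma|^2}\,d\rho\geq\frac{\tr(B\mu')}{k}=\frac{\log|\det g|^2}{kN'}.$$
Hence $F(s,g\sigma)\leq F(s,\sigma)$.

Equality forces $|g\sigma|/|\sigma|$ to be constant. Therefore all maximizers define the same measure $\rho$ and the same matrix $\mu$. At each of them, the derivative of $F(e^{uA/2}s,\sigma)$ at $u=0$ is the stated number. Locally, $f$ is the maximum of a compact $C^1$ family of functions, so it has this derivative too.
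\end{proof}

\begin{Prop}\label{convex}
For every $s$ and every Hermitian $A$, the function $u\mapsto f(e^{uA/2}s)$ is convex on $\mathbb{R}$.
\end{Prop}

\begin{proof}
Put $s(u)=e^{uA/2}s$ for $u\in\mathbb{C}$. The continuous function $f(s(u))$ depends only on $\operatorname{Re}u$, so it suffices to show that it is subharmonic. Let $U$ be a disc with centre $u_0$, let $\sigma_0$ be a maximizer for $s(u_0)$, and put $Z_0=Z(s(u_0),\sigma_0)$. For a holomorphic map $\sigma\colon U\to W_k^{N'}$ with $\sigma(u_0)=\sigma_0$, let $\bar Z(\sigma)$ be the average of $Z(s(u),\sigma(u))$ over $U$. It is finite for the constant map. We claim that
\begin{equation}\label{inf}
\inf_\sigma\bar Z(\sigma)\leq Z_0 .
\end{equation}

Put $H=\Delta_++\e^{-1}L_\e+tL$ on $\tilde X$. As $\Delta_-$ is exceptional, multiplication by the equation of $p\Delta_-$ identifies $H^0(X,kL)$ with $H^0(\tilde X,p(K_{\tilde X}+H))$. Under this identification $\nu_{s(u),\sigma}=|\sigma|^{2/p}e^{-\Phi_u}$, where
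$$\Phi=\sum_{\delta_i>0}\delta_i\log|z_i|^2+\frac1{\e m}\log|s(u)|^2+t\phi_0$$
is a plurisubharmonic weight on $H$ over $\tilde X\times U$.

Given $\sigma$ with $\bar Z(\sigma)<\infty$, consider the plurisubharmonic weight
$$\Psi=(1-1/p)\log|\sigma(u)|^2+\Phi$$
on the line bundle $(p-1)K_{\tilde X}+pH$. We have $\int|\sigma_0|^2e^{-\Psi_{u_0}}=Z_0$. Apply Fact \ref{OT} to each entry of $\sigma_0$. We obtain an extension $\tilde\sigma$ such that the average of $\int|\tilde\sigma(u)|^2e^{-\Psi_u}$ is at most $Z_0$. By H\"older's inequality,
$$\bar Z(\tilde\sigma)\leq Z_0^{1/p}\,\bar Z(\sigma)^{1-1/p}.$$
In particular, the entries of $\tilde\sigma(u)$ lie in $W_k$ for almost all $u$, and hence for all $u$. Iterating this construction proves (\ref{inf}).

Now average the inequality $f(s(u))\geq F(s(u),\sigma(u))$ over $U$. The function $\log|\det\sigma(u)|$ is subharmonic, $\log|\det s(u)|$ is harmonic, and the average of $\log Z$ is at most $\log\bar Z(\sigma)$. So the average of $f(s(u))$ is at least
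$$f(s(u_0))-\e\log(\bar Z(\sigma)/Z_0).$$
We conclude by (\ref{inf}).
\end{proof}

The slopes of $f$ at infinity are the differences of weights studied in section \ref{sec.adjoint}.

\begin{Prop}\label{slope}
Let $a\in\mathbb{Z}^N$ and $A=\operatorname{diag}(a)$. For any choice of good model,
$$\lim_{u\to\infty}\frac{f(e^{uA/2}s)}{u}=\frac{\bar\lambda_k(s,a)}k-\frac{\bar a}m .$$
\end{Prop}

\begin{proof}
Put $\tau=e^{-u/2}$, so that $s(u):=e^{uA/2}s=(\tau^{-a_i}s_i)$. We regard the measures as living on the fibre $\X_\tau$. Near a point of $\X_0$, choose coordinates with $\tau=\prod z_\alpha^{b_\alpha}$, and let $z'$ denote the other coordinates, which include equations for the components of $\Delta$. The form
$$\Omega=\Bigl(\bigwedge d\log z_\alpha\wedge dz'\Bigr)\Big/d\log\tau$$
generates $K_{\X/\mathbb{P}^1}+\X_{0,\mathrm{red}}-\X_0$. For $\sigma\in W_k$, let $g_\sigma$ be its local coefficient as a rational section of $k\cA$. The sections $\tau^{-a_i}s_i$ generate $m\cQ$. So, up to factors bounded above and below independently of $\tau$ and $\sigma$,
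\begin{equation}\label{local}
\nu_{s(u),\sigma}\asymp|g_\sigma|^{2/p}\prod|z'_i|^{-2\delta_i}\,|\Omega|^2 .
\end{equation}
By definition, $g_\sigma$ has order at least $b_\alpha\lambda(\sigma)$ along each $E_\alpha$, with equality for some $\alpha$. Choose a compatible basis $\sigma_1,\dots,\sigma_{N'}$ of $W_k$, with adjoint weights $\lambda_j$.

\emph{Lower bound.} Locally $|g_{\sigma_j}|=O(\tau^{\lambda_j}\prod_{\delta_i=1}|z'_i|)$. Thus the factors in the variables $z'$ are integrable in (\ref{local}), and integration in the variables $z_\alpha$ contributes $O(u^n)$. The basis $(\tau^{-\lambda_j}\sigma_j)$ therefore has $Z=O(u^n)$. Hence
$$f(s(u))\geq u(\bar\lambda_k/k-\bar a/m)-O(\log u).$$

\emph{Upper bound.} For each $\alpha$, choose a small polydisc around a general point of $E_\alpha$. In it, the sheet $z_\alpha=\tau^{1/b_\alpha}$ of $\X_\tau$ is parametrized by $z'$. On this sheet, $\tau^{-\lambda_j}g_{\sigma_j}$ converges uniformly, as $\tau\to0$, to a holomorphic function $h_{j\alpha}(z')$.

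The $N'$ tuples $(h_{j\alpha})_\alpha$ are linearly independent. Indeed, suppose that $(c_j)$ is a relation among them. By the $\mathbb{G}_m$-action, so is $(r^{\lambda_j}c_j)$ for all real $r$ near $1$. We may therefore assume that only one weight $\lambda$ occurs in the relation. It then says that $\sum c_j\sigma_j$ has adjoint weight greater than $\lambda$, and compatibility gives $c=0$.

By (\ref{local}) and compactness of the unit sphere, there is $c_0>0$ such that
$$Z\Bigl(s(u),\sum c_j\tau^{-\lambda_j}\sigma_j\Bigr)\geq c_0|c|^{2/p}$$
for all $c\in\mathbb{C}^{N'}$ and all large $u$. Write an arbitrary basis of $W_k$ as $\sigma=g\cdot(\tau^{-\lambda_j}\sigma_j)$. Applying the last inequality to each row of $g$, and then Hadamard's inequality, we get
$$|\det g|^2\leq(Z(s(u),\sigma)/c_0)^{pN'}.$$
Since $p=\e k$, it follows that $F(s(u),\sigma)\leq u(\bar\lambda_k/k-\bar a/m)+O(1)$, uniformly in $\sigma$.
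\end{proof}

\section{Log K-semistability and balanced bases}\label{sec.criterion}

We write $\|\cdot\|_1$ for the trace norm, which is dual to the operator norm.

\begin{Def}
Let $s$ be a basis of $H^0(mL_\e)$ and $\sigma$ a basis of $W_k$. The couple $(s,\sigma)$ is \emph{$\eta$-balanced} if
$$\mu'(s,\sigma)=I/N'\qquad\text{and}\qquad\|\mu(s,\sigma)-I/N\|_1\leq\eta .$$
\end{Def}

\begin{Thm}\label{criterion}
Let $((X,D),L)$ be a log canonical polarized pair, let $t\geq0$ be rational, and fix $\phi_0$. The following are equivalent.

{\rm (a)} $\gamma((X,D),L)\geq-t$.

{\rm (b)} There is a constant $C$ such that a $C\e^2$-balanced couple exists for every small rational $\e>0$, every sufficiently large and divisible $m$ {\rm (}depending on $\e${\rm )}, and every sufficiently large and divisible $k$ {\rm (}depending on $\e$ and $m${\rm )}.

In particular, for $t=0$, condition {\rm (b)} characterizes log K-semistability.
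\end{Thm}

\begin{proof}
(a)$\Rightarrow$(b). Take $\e,m,k$ as in Corollary \ref{finite}, with $2/m\leq\e^2$. We first bound the slope at infinity of $f(e^{uA/2}s)$ for arbitrary $s$ and $A$.

Suppose that the eigenvalues of $A$ lie in $[0,m]$. After a unitary change of $s$, we may assume that $A$ is diagonal. By (\ref{Lip}), rounding its entries to integers changes the slope by at most $2/m$. Corollary \ref{finite} and Proposition \ref{slope} thus show that the slope is at least $-(C_2+1)\e^2$. Adding a scalar matrix to $A$ has no effect on $f$. So, applying this to $m(A+I)/2$, we see that every $A$ with $\|A\|=1$ has slope at least
$$-\kappa,\qquad\text{where }\ \kappa=2(C_2+1)\e^2/m .$$

Fix a basis $s_0$. By Proposition \ref{convex}, the quotient
$$\bigl(f(e^{uA/2}s_0)-f(s_0)\bigr)/u$$
is non-decreasing in $u>0$. It is continuous in $A$. By compactness of the sphere $\|A\|=1$, there is $u_1$ such that it exceeds $-3\kappa/2$ for all such $A$ and all $u\geq u_1$.

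On the space of bases modulo unitary matrices, consider the distance $d(s,gs)=\|\log(g^*g)\|$. We have just shown that $f+2\kappa\,d(s_0,\cdot)$ tends to $+\infty$ at infinity. Let $s$ be a point where it is minimal. The triangle inequality gives
$$f(e^{uA/2}s)\geq f(s)-2\kappa|u|\,\|A\|$$
for all $u$ and $A$. Let $\sigma$ maximize $F(s,\cdot)$. By Proposition \ref{derivative}, we have $\mu'=I/N'$ and
$$\|\mu-I/N\|_1\leq2\kappa m=4(C_2+1)\e^2 .$$

(b)$\Rightarrow$(a). Let $\cL$ be a test configuration of $(X,L)$. We must show that $M_t(\cL)\geq0$. After pulling back, we may assume that $\cL$ lives on the normalized blow up $\mathcal{B}$ of a flag ideal. Since $M_t$ is continuous in $\cL$, we may also assume that $\cL$ is relatively ample. Fix a good model dominating $\mathcal{B}$.

For small $\e$, the divisor $\cQ=\cL-\e T$ is an ample test configuration of $(X,L_\e)$. Its weights in degree $m$ have absolute value at most $Rm$, where $R$ depends only on $\cL$. Choose $m$ as in (b), so large that $m\cQ$ is generated by its sections over $\mathbb{A}^1$. Let $(s,\sigma)$ be a $C\e^2$-balanced couple.

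A unitary change of $s$ preserves this condition. So we may assume that $s$ is compatible with the filtration defined by $\cQ$. Let $a_i$ be the weight of $s_i$. The sections $\tau^{-a_i}s_i$ generate $m\cQ$, so the construction of section \ref{sec.adjoint} returns $\cQ$, whatever $k$ and $s$ are. By Propositions \ref{derivative}, \ref{convex} and \ref{slope},
$$\frac{\bar\lambda_k(s,a)}k-\frac{\bar a}m\geq\frac1m\tr\bigl(\operatorname{diag}(a)(\mu-I/N)\bigr)\geq-RC\e^2 .$$
Letting $k\to\infty$ and then $m\to\infty$, we obtain
\begin{equation}\label{energy}
E(\cP)-E(\cQ)\geq-RC\e^2 .
\end{equation}

Here the adjoint is $\cA=\cL+\e\sum A_\alpha E_\alpha$. By Fact \ref{basic} (iii) and Proposition \ref{model} (ii),
$$E(\cP)\leq E(\cL)+\e V^{-1}\sum A_\alpha(E_\alpha.\cL^n).$$
On the other hand,
$$E(\cQ)=\frac{((\cL-\e T)^{n+1})}{(n+1)((L-\e T)^n)}=E(\cL)-\e\Bigl(\frac{(T.\cL^n)}V-bE(\cL)\Bigr)+O(\e^2).$$
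By (\ref{Mt}) and (\ref{K}), these two formulas give
$$E(\cP)-E(\cQ)\leq\e M_t(\cL)+O(\e^2).$$
Compare this with (\ref{energy}), divide by $\e$, and let $\e\to0$.
\end{proof}

\section{Log K-semistability of products}

For polarized pairs $((X_i,D_i),L_i)$, $i=1,2$, their \emph{product} is
$$X=X_1\times X_2,\qquad D=D_1\times X_2+X_1\times D_2,\qquad L=L_1+L_2 .$$

\begin{Thm}\label{main}
{\rm (i)} The product of two polarized pairs is log K-semistable if and only if both factors are log K-semistable.

{\rm (ii)} Let $\gamma_1,\gamma_2$ be the stability thresholds of two log canonical polarized pairs, and let $\gamma$ be that of their product. Then
$$\min\{\gamma_1,\gamma_2,0\}\leq\gamma\leq\min\{\gamma_1,\gamma_2\}.$$
In particular, $\gamma=\min\{\gamma_1,\gamma_2\}$ unless both $\gamma_1$ and $\gamma_2$ are positive.
\end{Thm}

\begin{Rem}
When the pairs are klt and $L_i=-(K_{X_i}+D_i)$, assertion (i) is the semistable case of Zhuang's theorem \cite{Zhu20}. In general, the polarizations can be rescaled independently. So the product of two log K-semistable pairs is log K-semistable for $c_1L_1+c_2L_2$, for all positive rational $c_1,c_2$.
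\end{Rem}

\begin{proof}[Proof of Theorem \ref{main}]
A test configuration $(\X_1,\cL_1)$ of the first factor gives the test configuration $(\X_1\times X_2,\cL_1+L_2)$ of the product. Expanding the intersection numbers shows that the two have the same energy, norm and Mabuchi invariant. The same holds for the second factor. This proves the upper bound in (ii) and the ``only if'' part of (i). By Fact \ref{basic} (iv), the ``if'' part follows from the lower bound in (ii), which we now prove.

Let $t\geq0$ be a rational number with $\gamma_1,\gamma_2\geq-t$. It suffices to show that $\gamma\geq-t$. A product of log resolutions of the factors shows that $(X,D)$ is log canonical. It also shows that the non-klt locus of $(X,D)$ is the union of the preimages of the non-klt loci of the factors. We have $T=T_1+T_2$, and hence
$$H^0(mL_\e)=H^0(mL_{1,\e})\otimes H^0(mL_{2,\e}),\qquad W_k=W_{1,k}\otimes W_{2,k}.$$
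For $\phi_0$ we take the sum of the weights chosen on the factors.

By Theorem \ref{criterion}, there is a constant $C$ such that both factors have $C\e^2$-balanced couples $(s^{(i)},\sigma^{(i)})$ for the same $\e,m,k$, in the range described there. Put
$$s=s^{(1)}\otimes s^{(2)},\qquad\sigma=\sigma^{(1)}\otimes\sigma^{(2)} .$$
Then $|s|=|s^{(1)}||s^{(2)}|$ and $|\sigma|=|\sigma^{(1)}||\sigma^{(2)}|$, so the measure $\rho$ is the product $\rho_1\times\rho_2$. By Fubini's theorem,
$$\mu'=\mu'_1\otimes\mu'_2=I/N',\qquad\mu=\mu_1\otimes\mu_2 .$$
The trace norm is multiplicative under tensor products, and positive matrices of trace one have trace norm one. Therefore
$$\Bigl\|\mu-\frac IN\Bigr\|_1\leq\Bigl\|\Bigl(\mu_1-\frac I{N_1}\Bigr)\otimes\mu_2\Bigr\|_1+\Bigl\|\frac I{N_1}\otimes\Bigl(\mu_2-\frac I{N_2}\Bigr)\Bigr\|_1\leq2C\e^2 .$$
Thus the product satisfies condition (b) of Theorem \ref{criterion}, and $\gamma\geq-t$.
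\end{proof}

\begin{Cor}
Let $((X,D),L)$ be log K-semistable, with $\dim X\geq2$. Then every symmetric power of $X$, with the induced boundary and polarization, is log K-semistable.
\end{Cor}

\begin{proof}
The power $X^r$ is log K-semistable by Theorem \ref{main}. The map $X^r\to\operatorname{Sym}^rX$ is \'etale in codimension one. Normalize a test configuration of $\operatorname{Sym}^rX$ in the function field of $X^r\times\mathbb{A}^1$. The resulting finite map has ramification divisors only in the central fibre, so it pulls back $K^{\log}$ to $K^{\log}$. By the projection formula, the two test configurations have the same Mabuchi invariant.
\end{proof}

\begin{Rem}\label{uniform}
To prove $\gamma=\min\{\gamma_1,\gamma_2\}$ when both thresholds are positive, one would like to take $t<0$. The weight $\Phi$ in Proposition \ref{convex} is then no longer plurisubharmonic in general, and our proof of convexity fails. We leave open this equality, as well as the uniform K-stability of a product of uniformly K-stable singular pairs.
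\end{Rem}

\end{document}
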